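\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{props}[pro]{Properties}
\newtheorem{facts}[pro]{Facts}

\theoremstyle{definition}
\newtheorem{dfn}[pro]{Definition}
\newtheorem{example}[pro]{Example}
\newtheorem{question}[pro]{Question}
\newtheorem{rmkk}[pro]{Remark}

\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\del}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tree}{\mathcal T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fix}{\operatorname{Fix}}

\title[A Tower of Non-Haken Hyperbolic 3-Manifolds]{An Infinite Tower of\\ Non-Haken Hyperbolic 3-Manifolds\\ and the Growth of its Heegaard Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

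\begin{document}

\begin{abstract}
We construct a closed hyperbolic 3-manifold that has infinitely many non-Haken finite covers. The covers form a tower $\cdots\to M_2\to M_1\to M_0$ in which every step is cyclic of degree three. Writing $d=3^j$ for the degree of $M_j\to M_0$, we also estimate the Heegaard genus:
$$\sqrt d-1\ \leq\ g(M_j)\ \leq\ 2\sqrt d+2.$$
\noindent Thus covers whose Heegaard genus is sublinear in the degree need not be Haken.
\end{abstract}

\maketitle

\section{Statements of results}

This paper concerns the non-Haken finite covers of a closed hyperbolic 3-manifold. Once a manifold is Haken so are all its finite covers, and by Agol \cite{agol-vh} every closed hyperbolic 3-manifold has a Haken finite cover. Heegaard theory works best for the covers that are not Haken, since by Casson and Gordon \cite{casson-gordon} their minimal genus Heegaard surfaces are strongly irreducible. For instance, this lets Rieck and Rubinstein \cite{rr} prove $g(N)\leq 4g(M)-3$ for a double cover $M\to N$ of orientable manifolds with $M$ hyperbolic and non-Haken. (We write $g(\cdot)$ for Heegaard genus.)

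It is natural to ask whether the non-Haken covers run out, that is, whether every cover of large enough degree is Haken. We show that the answer is no.

\begin{thm}[Non-Haken Tower]
\label{thm:tower}
There is an infinite sequence of unbranched three-fold cyclic covers
$$\cdots\to M_2\to M_1\to M_0$$
in which every $M_j$ is a closed, orientable, non-Haken hyperbolic 3-manifold.
\end{thm}

We know of no earlier example of infinitely many commensurable non-Haken closed hyperbolic 3-manifolds. The closest results are of two kinds. Infinite towers of hyperbolic rational homology spheres were found by Baker, Boileau and Wang \cite{bbw}, and, with injectivity radius tending to infinity, by Calegari and Dunfield \cite{calegari-dunfield} and Boston and Ellenberg \cite{boston-ellenberg}. These results exclude non-separating surfaces but not separating ones. Agol \cite{agol-small} constructed non-Haken manifolds of arbitrarily large Heegaard genus. He chooses a Dehn filling separately for each example, so his manifolds do not come as covers of a fixed manifold.

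We also find the order of growth of the Heegaard genus in the tower.

\begin{thm}[Genus in the Tower]
\label{thm:genus}
The manifolds of Theorem~\ref{thm:tower} can be chosen so that the following holds for every $j$, with $d=3^j$. The manifold $M_j$ has an orientation preserving involution with at least $\sqrt d$ fixed circles, and
$$\sqrt d-1\ \leq\ \dim H_1(M_j;\Z/2)\ \leq\ g(M_j)\ \leq\ 2\sqrt d+2.$$
\end{thm}

\begin{rmkk}
As part of his approach to the virtual Haken conjecture, Lackenby \cite{lackenby} conjectured that the genus of a strongly irreducible Heegaard surface in a cover of a fixed closed hyperbolic manifold is at least linear in the degree. By \cite{casson-gordon} this would force a sequence of covers with sublinear Heegaard genus to be eventually Haken. Theorems~\ref{thm:tower} and~\ref{thm:genus} show that even this consequence is false. The Cheeger constant of a closed hyperbolic manifold $M$ is at most $8\pi(g(M)-1)/\operatorname{Vol}(M)$ \cite{lackenby}, so the Cheeger constants of the $M_j$ tend to zero as well.
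\end{rmkk}

\begin{rmkk}
The involution makes $M_j$ a double branched cover. Rieck and Rubinstein \cite{rr} bound the bridge number of the branch set, with respect to a suitable Heegaard surface of the quotient, by $8g(M_j)-6$. Here the branch set has at least $\frac12 g(M_j)-1$ components, so their bound has the right order of growth along the tower.
\end{rmkk}

The manifold $M_0$ is a Dehn filling of a manifold $X_0$ made of three blocks glued along pairs of pants. This way of building hyperbolic manifolds is taken from Agol \cite{agol-small} and from Costantino and D.~Thurston \cite{costantino-thurston}, although our block is different. It is chosen so that $M_j$ maps to a Euclidean orbifold and behaves much like a Seifert fibered space over it.

The main difficulty is that a single filling of $X_0$ must serve for all the covers, in which the number of filled tori is unbounded. The usual tool for controlling incompressible surfaces under filling is Hatcher's theorem \cite{hatcher}, which treats one manifold at a time. We replace it by Proposition~\ref{pro:elliptic}. Its proof is an estimate for actions on trees that is uniform in the cover and that applies when all the filling coefficients are large and of the same sign.

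Our covers $M_j\to M_0$ are not regular for $j\geq2$, and their injectivity radii are bounded. Question~\ref{que} lists what this leaves open.

\section{Outline}

\noindent {\bf Section~\ref{s:background}:} Conventions and the standard results that we use.

\smallskip

\noindent {\bf Section~\ref{s:examples}:} We describe a tower of Euclidean orbifolds $O_j$. The Seifert fibered spaces over them are the model for our proof.

\smallskip

\noindent {\bf Section~\ref{s:block}:} We define the block and establish its two algebraic properties.

\smallskip

\noindent {\bf Section~\ref{s:tower}:} We assemble the manifolds $M_j$, which depend on an integer $k$, and record their structure in Properties~\ref{props}.

\smallskip

\noindent {\bf Section~\ref{s:elliptic}:} We show that for $k$ large, independently of $j$, the group of every block has a fixed point whenever $\pi_1(M_j)$ acts on a tree.

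\smallskip

\noindent {\bf Section~\ref{s:vertical}:} We show that the surface lying over a simple closed curve in $O_j$ bounds a handlebody.

\smallskip

\noindent {\bf Section~\ref{s:fixed}:} Proof of Theorem~\ref{thm:tower}.

\smallskip

\noindent {\bf Section~\ref{s:genus}:} Proof of Theorem~\ref{thm:genus}.

\section{Background}
\label{s:background}

All 3-manifolds are orientable; see \cite{hempel} or \cite{jaco} for their basic theory. A closed irreducible 3-manifold is {\it Haken} if it contains a two-sided incompressible surface of positive genus. Such a surface splits the fundamental group as a non-trivial amalgam or HNN extension, so the group acts on a tree with no fixed point. We will show that $\pi_1(M_j)$ has no such action.

A {\it tree} is a simplicial tree with edges of length one, and groups act without inverting edges. We will meet $\R$-trees once, as limits. For an isometry $h$ put $\ell(h)=\min_x\dist(x,hx)$. If $\ell(h)=0$ then $h$ is {\it elliptic}, and $\Fix(h)$ is a closed subtree. Otherwise $h$ is {\it hyperbolic}, and it translates a unique line, its {\it axis}, by $\ell(h)$. The following facts hold for trees and $\R$-trees; see \cite{serre} and \cite{culler-morgan}.

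\begin{facts}
\label{facts}
\begin{enumerate}
\item For every point $x$ we have $\ell(h)=\max\{0,\dist(x,h^2x)-\dist(x,hx)\}$. Also $\ell(h^n)=|n|\ell(h)$.
\item If $h$, $h'$ and $hh'$ are elliptic then $h$ and $h'$ have a common fixed point.
\item Finitely many subtrees that intersect pairwise have a common point.
\item An isometry that commutes with a hyperbolic isometry acts on its axis by a translation.
\end{enumerate}
\end{facts}

We use the following case of Thurston's hyperbolization theorem for pared manifolds; see \cite{morgan}.

\begin{thm}
\label{thm:pared}
Let $H$ be a handlebody of genus at least three, and let $A\subset\del H$ be a union of disjoint annuli whose complement in $\del H$ consists of pairs of pants. Suppose that the cores of the annuli generate maximal cyclic subgroups of $\pi_1(H)$, no two of them conjugate. Then $H\setminus A$ has a complete hyperbolic metric of finite volume with totally geodesic boundary.
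\end{thm}

We also use Thurston's Dehn filling theorem \cite{thurston}. After excluding finitely many slopes on each cusp of a finite volume hyperbolic 3-manifold, every filling is hyperbolic and the cores of the added solid tori are geodesics.

The next lemma is how we recognize handlebodies.

\begin{lem}
\label{lem:handlebody}
Let $M$ be a closed hyperbolic 3-manifold, and let $N\subset M$ be a compact connected 3-dimensional submanifold with non-empty connected boundary. If $\pi_1(N)$ is virtually free then $N$ is a handlebody.
\end{lem}

\begin{proof}
A sphere in $N$ bounds a ball in $M$. Since $M\setminus N$ is connected, this ball lies in $N$ or contains $M\setminus N$. In the second case $\pi_1(M)$ would be a free factor of $\pi_1(N)$, but $\pi_1(M)$ is not virtually free. So $N$ is irreducible. Cut $N$ along compressing disks until the boundary is incompressible. A virtually free group does not contain the group of a closed surface of positive genus, so the resulting pieces are balls.
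\end{proof}

\section{Examples}
\label{s:examples}

Let $\zeta=e^{2\pi i/3}$, $\Lambda=\Z[\zeta]$ and $\theta=\sqrt{-3}$. The ideal $\theta\Lambda=(1-\zeta)\Lambda$ has index three in $\Lambda$. Let $\Delta$ be the tiling of $\C$ by unit equilateral triangles with vertex set $\Lambda$. For $j\geq0$ define
$$Q_j=\{z\mapsto \zeta^rz+c\ :\ r\in\Z/3,\ c\in\theta^{j+1}\Lambda\},\qquad O_j=\C/Q_j.$$
Reducing $c$ modulo $\theta^{j+2}\Lambda$ is a homomorphism, so $Q_{j+1}$ is a normal subgroup of index three in $Q_j$. The centers of the rotations in $Q_j$ are the points of $\theta^j\Lambda$. The orbifold $O_j$ is the double of an equilateral triangle of side $3^{j/2}$, that is, a sphere with three cone points of order three. The tiling $\Delta$ descends to $O_j$, and the cone points are vertices. The tiling of $O_0$ has two triangles, three edges and three vertices.

\begin{example}
\label{ex:nil}
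Let $N_0$ be a Seifert fibered space over $O_0$ with non-zero Euler number. Its pullback $N_j$ over $O_j$ also has non-zero Euler number, and is non-Haken for two reasons. First, a two-sided incompressible surface in $N_j$ can be made vertical or horizontal \cite{jaco}, and the Euler number excludes horizontal surfaces. Second, a simple closed curve in $O_j$ bounds a disk with at most one cone point, so a vertical torus bounds a solid torus.
\end{example}

Our proof has the same two parts. The filling coefficient $k$ takes the role of the Euler number, and handlebodies take the role of solid tori.

\begin{example}
If $\pi_1(M)$ maps onto $Q_j$, then $M$ has a three-fold cover whose group maps onto the translation subgroup $\Z^2$. So each manifold in our tower will have a Haken three-fold cover as well as a non-Haken one.
\end{example}

\section{The Block}
\label{s:block}

Let $F$ be the torus $\R^2/\Z^2$ with two small open round disks of equal radius removed, centered at $(0,0)$ and $(\frac12,\frac12)$. Call the corresponding boundary circles $\del_0F$ and $\del_1F$. The two {\it horizontal circles} $y=\pm\frac14$ cut $F$ into pairs of pants $P_0$ and $P_1$. The two {\it vertical circles} $x=\pm\frac14$ cut $F$ into pairs of pants $P_0'$ and $P_1'$. We number them so that $P_i$ and $P'_i$ contain $\del_iF$.

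\begin{dfn}
The {\it block} is $B=F\times[0,1]$ together with six annuli in its boundary. The two {\it white annuli} are the components of $\del F\times[0,1]$. The four {\it black annuli} are thin neighborhoods of the horizontal circles in $F\times\{0\}$ and of the vertical circles in $F\times\{1\}$. The cores of the six annuli are the {\it cuffs} of $B$. The rest of $\del B$ consists of four pairs of pants, which we identify with $P_0$, $P_1$, $P'_0$ and $P_1'$.
\end{dfn}

The cuffs project to six essential, pairwise non-isotopic simple closed curves in $F$. So Theorem~\ref{thm:pared} applies to $B$, which is a handlebody of genus three.

The map $(x,y)\mapsto(-x,-y)$ induces an orientation preserving involution $f$ of $B$. It rotates each white annulus by a half turn, exchanges the two black annuli on each side, and preserves each pair of pants. Its fixed set consists of two arcs. The arc over $(\frac12,0)$ joins $P_0$ to $P_1'$, and the arc over $(0,\frac12)$ joins $P_1$ to $P_0'$.

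\begin{lem}
\label{lem:F}
With a base point on $\del_iF$ we have
$$\pi_1(F)=\pi_1(P_i)*_{\pi_1(\del_iF)}\pi_1(P_i').$$
For $i=0$ there are bases $a,b$ of $\pi_1(P_0)$ and $a',b'$ of $\pi_1(P_0')$ with $ab=a'b'$, such that the six cuffs are represented by
$$a,\quad b,\quad a',\quad b',\quad ab,\quad b'a^{-1}a'a.$$
\end{lem}

\begin{proof}
Translation by $(\frac12,\frac12)$ exchanges the two cases, so take $i=0$. Let $s_1,s_2,s_3,s_4$ be the sides of the square $|x|+|y|=\frac12$, traversed counterclockwise from $(\frac12,0)$. Their images form a spine of $F$ with two vertices and four edges. The circle $\del_0F$ is homotopic to $s_1s_2s_3s_4$, and $\del_1F$ is homotopic to $s_1s_4s_3s_2$.

The group of $P_0$ is generated by the horizontal loops $a=s_1s_2$ and $b=s_3s_4$. Based at $(0,\frac12)$, the group of $P_0'$ is generated by the vertical loops $s_2s_3$ and $s_4s_1$. Moving the base point a quarter turn along $\del_0F$ turns these into $a'=s_1s_2s_3s_1^{-1}$ and $b'=s_1s_4$. Now $ab=a'b'$, and $a,b,b'$ is a free basis of $\pi_1(F)$. This gives the amalgam. Finally, $b'a^{-1}a'a=s_1s_4s_3s_2$.
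\end{proof}

\begin{lem}
\label{lem:rigid}
If $\pi_1(B)$ acts on an $\R$-tree and all six cuffs are elliptic, then $\pi_1(B)$ has a fixed point.
\end{lem}

\begin{proof}
By Facts~\ref{facts}(2), both $\langle a,b\rangle$ and $\langle a',b'\rangle$ have fixed points. Suppose that their fixed sets are disjoint, and let $[x,x']$ be the shortest segment from the first set to the second. The element $ab=a'b'$ fixes both ends of this segment, and hence all of it. So a point of $[x,x']$ that is fixed by $a$ is also fixed by $b$, and must be $x$. In the same way, the only point of $[x,x']$ fixed by $a'$ or by $b'$ is $x'$.

It follows that $[x',x]\cup[x,a^{-1}x']$ is a segment. It meets $\Fix(b')$ only at its end $x'$, and it meets $\Fix(a^{-1}a'a)$ only at its other end. So these two subtrees are disjoint. By Facts~\ref{facts}(2) the cuff $b'a^{-1}a'a$ is not elliptic, a contradiction.
\end{proof}

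\section{Constructing the Tower}
\label{s:tower}

\noindent {\bf Step One: gluing three blocks.} Take an oriented copy $B_e$ of the block for each edge $e$ of $O_0$. Match $\del_0F$ and $\del_1F$ with the two ends of $e$, and match $F\times\{0\}$ and $F\times\{1\}$ with the two sides of $e$. The four pairs of pants of $B_e$ then correspond to the four corners of triangles that lie along $e$.

Every corner lies along two edges. Glue the two pairs of pants that correspond to it by an orientation reversing homeomorphism that commutes with $f$. The symmetries of $F$ provide such homeomorphisms, and they match white boundary circles isometrically. The white annuli at each vertex close up to a {\it white torus}. The six black annuli that face a given triangle close up to one torus or to two, and composing one of the three gluings with $f$ switches between these outcomes. We choose the gluings so that each triangle has two {\it black tori}. Each of them contains one annulus from each block, and $f$ exchanges the two.

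Call the resulting manifold $X_0$. Its interior is hyperbolic of finite volume. To see this, give each block the metric of Theorem~\ref{thm:pared}. Every homeomorphism between hyperbolic thrice punctured spheres is isotopic to an isometry, so the metrics can be glued. Horospherical annuli of a fixed small circumference fit together to form tori, so the resulting metric is complete.

\medskip

\noindent {\bf Step Two: marking.} In each of the six pairs of pants of $X_0$ choose a base point and three {\it legs}. These are arcs, disjoint except at the base point, that join it to the three boundary circles. In each annulus choose a spanning arc that joins the ends of two legs. Make the choices so that $f$ permutes the spanning arcs of the black annuli. A {\it marked path} in a block leaves a base point along a leg, follows one spanning arc or goes once around one boundary circle, and then runs along a leg to a base point.

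For a boundary torus $T$, let $\mu_T$ be a cuff on $T$ and let $\lambda_T$ be the closed curve formed by the spanning arcs. Orient these curves so that $\mu_T\cdot\lambda_T=+1$ in the boundary orientation of $T$.

\medskip

\noindent {\bf Step Three: filling.} Let $k$ be a positive integer not divisible by three. Let $M_0$ be obtained from $X_0$ by filling
$$\text{each black torus along }\lambda_T+k\mu_T,\qquad \text{each white torus along }3\lambda_T+k\mu_T.$$
We always take $k$ so large that the Dehn filling theorem applies.

\medskip

\noindent {\bf Step Four: the projection to $O_0$.} Divide $O_0$ into a small {\it vertex disk} about each vertex, a thin {\it rectangle} along each edge, and the {\it hexagon} that remains of each triangle.

For a triangle $t$, let $Y_t\subset M_0$ be the union of its two black solid tori and product neighborhoods of the three pairs of pants at its corners. The boundary of $Y_t$ consists of three copies of $F$, which we call its {\it sides}, and three annuli on white tori. What remains of each block is again a copy of $F\times[0,1]$. The solid torus $W_v$ that fills the white torus at a vertex $v$ is Seifert fibered by curves parallel to the cuffs, with one exceptional fiber of order three.

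We define $p:M_0\to O_0$ piece by piece. On $W_v$ it is the Seifert projection to the vertex disk. On $F\times[0,1]$ it is the map $\varphi\times\mathrm{id}$ to the rectangle $[0,1]\times[0,1]$, where $\varphi:F\to[0,1]$ satisfies $\varphi^{-1}(i)=\del_iF$ for $i=0,1$. We extend it over $Y_t$ so that the interior goes to the interior of the hexagon.

The meridian of $W_v$ projects to the cube of a loop about $v$. So $p$ induces a homomorphism from $\pi_1(M_0)$ to the orbifold group $Q_0$. It is onto, because the pieces and the surfaces along which they meet are connected. Let $M_j$ be the cover that corresponds to the preimage of $Q_j$, and let $\widehat M$ be the cover that corresponds to the kernel.

\begin{props}
\label{props}
\begin{description}
\item[A] $M_j$ is closed and hyperbolic, and $M_{j+1}\to M_j$ is cyclic of degree three. The filling solid tori are $\pi_1$-injective.
\item[B] The preimage $X_j\subset M_j$ of $X_0$ is a union of homeomorphic lifts of the three marked blocks. Each boundary torus $T$ of $X_j$ consists of at most six annuli. With $\mu_T$ and $\lambda_T$ defined as in Step Two, it is filled along $q_T\lambda_T+k\mu_T$, where $q_T\in\{1,3\}$.
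\item[C] The projection lifts to maps $p:M_j\to O_j$ and $p:\widehat M\to\C$. Over a hexagon lies a copy of some $Y_t$, and over a rectangle lies $F\times[0,1]$. Over a vertex disk lies a fibered solid torus, which is a product unless the vertex is a cone point.
\item[D] $M_j$ has an involution that restricts to $f$ on every block.
\end{description}
\end{props}

\begin{proof}
Property {\bf A} holds by construction. The blocks and the $Y_t$ have trivial image in $Q_0$, so they lift homeomorphically. A white solid torus lifts homeomorphically at a cone point, and there $q_T=3$. At any other vertex it is covered three times. In that case $\mu_T$ lifts, $\lambda_T$ is covered three times, and $q_T=1$. This proves {\bf B} and {\bf C}.

The involutions of the blocks agree along the pairs of pants. They exchange the two black tori of each triangle, together with their filling slopes. On a white torus they give the half turn along the fibers, which extends over the fibered solid torus. This proves {\bf D}.
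\end{proof}

\section{The Cuffs are Elliptic}
\label{s:elliptic}

In this section we prove:

\begin{pro}
\label{pro:elliptic}
There is a number $k_0$, independent of $j$, with the following property. If $k>k_0$ and $\pi_1(M_j)$ acts on a tree, then every cuff is elliptic.
\end{pro}

We first make Lemma~\ref{lem:rigid} quantitative, using the limiting argument of Bestvina \cite{bestvina} and Paulin \cite{paulin}. When the group of a block $B$ acts on a tree, let $m(B)$ be the largest of the translation lengths of its six cuffs.

\begin{lem}
\label{lem:quantitative}
There is a constant $C$, depending only on the marked manifold $X_0$, with the following property. Let $B$ be a block of $X_0$, with universal cover $\widetilde B$, and let $\pi_1(B)$ act on a tree. Then the lifts to $\widetilde B$ of the four base points can be mapped equivariantly to the tree, so that the ends of each lift of a marked path have images at distance at most $C\,m(B)$.
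\end{lem}

\begin{proof}
Choose one lift of each base point. Send all four to a vertex $x$ and extend equivariantly. Each of the distances in question equals $\dist(x,sx)$ for some $s$ in a fixed finite set $S\subset\pi_1(B)$, and we may assume that $S$ generates. Let $\delta$ be the minimum of $\max_{s\in S}\dist(x,sx)$ over all vertices $x$. It suffices to show $\delta\leq C\,m(B)$.

If $m(B)=0$ then $\delta=0$ by Lemma~\ref{lem:rigid}. So if no constant works, there is a sequence of actions with $m(B)\geq1$ and $\delta/m(B)\to\infty$. Base each tree at a vertex that realizes $\delta$, divide the metric by $\delta$, and pass to an ultralimit. We obtain an action on an $\R$-tree in which every point is moved a distance at least one by some element of $S$. By Facts~\ref{facts}(1) all six cuffs are elliptic in the limit. This contradicts Lemma~\ref{lem:rigid}.
\end{proof}

Two adjacent blocks may send their common base point to points of the tree that are far apart. We measure the discrepancy by a quantity whose large terms cancel.

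\begin{dfn}
Let $h$ be an isometry of a tree, and let $x,y$ be points. If $h$ is elliptic, put $\omega_h(x,y)=0$. If $h$ is hyperbolic, orient its axis in the direction of translation. Then $\omega_h(x,y)$ is $\ell(h)$ times the signed distance from the projection of $x$ to the projection of $y$ on the axis.
\end{dfn}

This quantity does not change when an isometry is applied to $x$ and $y$ and conjugates $h$. It satisfies
\begin{gather*}
\omega_h(x,z)=\omega_h(x,y)+\omega_h(y,z),\qquad \omega_{h^{-1}}(y,x)=\omega_h(x,y),\\
|\omega_h(x,y)|\leq\ell(h)\dist(x,y).
\end{gather*}

\begin{lem}
\label{lem:pants}
Suppose that $h_1h_2h_3=1$, and that each $h_i$ moves each of $x$ and $y$ a distance at most $\delta$. Then
$$|\omega_{h_1}(x,y)+\omega_{h_2}(x,y)+\omega_{h_3}(x,y)|\leq 24\delta^2.$$
\end{lem}

\begin{proof}
Put $L=\dist(x,y)$. If $L\leq8\delta$ then each term is at most $8\delta^2$ in absolute value. So assume $L>8\delta$, and let $I$ be the set of points of $[x,y]$ at distance at least $\delta$ from both ends.

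The segment $[h_ix,h_iy]$ lies in $[h_ix,x]\cup[x,y]\cup[y,h_iy]$, so $h_iI\subset[x,y]$. For $z\in I$ the numbers $\dist(x,h_iz)$ and $\dist(x,z)$ differ by at most $\delta$. Hence $h_i$ shifts $I$ along $[x,y]$ by a signed amount $t_i$ with $|t_i|\leq\delta$. Applying $h_1h_2h_3$ to the midpoint of $I$ gives $t_1+t_2+t_3=0$.

If $t_i=0$ then $h_i$ is elliptic. Otherwise $\ell(h_i)=|t_i|$ and the axis of $h_i$ contains $I$. In both cases $\omega_{h_i}(x,y)=t_iL_i$ for some $L_i$ between $L-2\delta$ and $L$. So the sum equals $\sum t_i(L_i-L)$, which is at most $6\delta^2$ in absolute value.
\end{proof}

\begin{rmk}
This cancellation is a form of Hatcher's observation \cite{hatcher} that the boundaries of two surfaces carried by one branched surface have total intersection number zero. Here one of the two surfaces is a pair of pants.
\end{rmk}

\begin{proof}[Proof of Proposition~\ref{pro:elliptic}]
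Let $\pi_1(X_j)$ act on the tree through $\pi_1(M_j)$. By Property {\bf B} we may apply Lemma~\ref{lem:quantitative} to each block of $X_j$. Extend the resulting maps equivariantly to all the lifts of the blocks in the universal cover of $X_j$. Each lift of a base point now has two images in the tree, one from the block on each side of it.

Let $T$ be a boundary torus. Choose a plane that covers it, and regard $\mu=\mu_T$ and $\lambda=\lambda_T$ as deck transformations preserving this plane. The element $\lambda^{q_T}\mu^k$ acts trivially on the tree. If $\mu$ is hyperbolic then, by Facts~\ref{facts}(4), $\lambda$ translates the axis of $\mu$ by $-k\,\ell(\mu)/q_T$. So for every point $x$,
\begin{equation}
\label{eq:torus}
\omega_\mu(x,\lambda x)=-\frac{k}{q_T}\,\ell(\mu)^2.
\end{equation}
This also holds when $\mu$ is elliptic.

Lift the curve $\lambda_T$ to the chosen plane. It passes through the ends of lifted legs, which lead to lifted base points $z_1,\dots,z_r,z_{r+1}=\lambda z_1$. Let $x_i$ and $y_i$ be the images of $z_i$ given by the blocks before and after $z_i$. Then $x_{r+1}=\lambda x_1$, and
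\begin{equation}
\label{eq:telescope}
\omega_\mu(x_1,\lambda x_1)=\sum_{i=1}^r\omega_\mu(y_i,x_{i+1})+\sum_{i=1}^r\omega_\mu(x_i,y_i).
\end{equation}
We add the equations \eqref{eq:telescope} over all $T$ and estimate the two kinds of terms.

There is one term $\omega_\mu(y_i,x_{i+1})$ for each annulus of each block $B$. The points $z_i$ and $z_{i+1}$ are the ends of a lifted marked path of $B$, so this term is at most $C\,m(B)^2$ in absolute value.

There is one term $\omega_\mu(x_i,y_i)$ for each boundary circle of each pair of pants $P$. Consider the three terms that belong to one $P$, and let $B$ and $B'$ be the adjacent blocks. By equivariance we may compute all three at the same lift of the base point. Reversing both $\mu_T$ and $\lambda_T$ does not change a term. So we may also suppose that all three are computed with $\lambda_T$ crossing $P$ from $B$ to $B'$. Since $\mu_T\cdot\lambda_T=+1$ on every torus, the three curves $\mu_T$ are then oriented as the boundary of $P$, for one orientation of $P$.

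Thus the three terms are $\omega_{h_1}(x,y)$, $\omega_{h_2}(x,y)$ and $\omega_{h_3}(x,y)$, where $x$ and $y$ are the two images of one lifted base point. The $h_i$ are the marked loops of $P$, and in a suitable order their product is trivial. Each $h_i$ moves $x$ at most $C\,m(B)$ and moves $y$ at most $C\,m(B')$. By Lemma~\ref{lem:pants}, the sum of the three terms is at most $24C^2(m(B)^2+m(B')^2)$ in absolute value.

Each block has six annuli and four pairs of pants, and each torus has at most six annuli. The numbers \eqref{eq:torus} are all non-positive. Therefore
$$\frac k3\sum_T\ell(\mu_T)^2\ \leq\ (6C+96C^2)\sum_Bm(B)^2\ \leq\ 6(6C+96C^2)\sum_T\ell(\mu_T)^2.$$
If $k>k_0=18(6C+96C^2)$, this forces $\ell(\mu_T)=0$ for every $T$.
\end{proof}

\section{$M_j$ Cut Open Along a Vertical Surface}
\label{s:vertical}

We begin with the piece $Y$ that lies over a hexagon. Denote its three pairs of pants by $R_1,R_2,R_3$, and denote the side between $R_i$ and $R_l$ by $F_{il}$.

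\begin{lem}
\label{lem:Y}
\begin{enumerate}
\item The group $\pi_1(Y)$ is free, and the group of each side is a free factor.
\item $\pi_1(Y)=\pi_1(F_{12})*_{\pi_1(R_1)}\pi_1(F_{13})$, and similarly at the other two corners.
\item If $\pi_1(Y)$ acts on a tree and the group of each side has a fixed point, then $\pi_1(Y)$ has a fixed point.
\end{enumerate}
\end{lem}

\begin{proof}
Each $R_i$ has one boundary circle on each of the two black solid tori. These circles are longitudes, since the filling slope meets a cuff once. Also $R_i$ deformation retracts to the union of these two circles and an arc. So $Y$ is homotopy equivalent to a graph with two vertices, a loop $u$ at one, a loop $u'$ at the other, and three edges $c_1,c_2,c_3$ from the first vertex to the second. Here $R_i$ corresponds to the subgraph $u\cup u'\cup c_i$, and $F_{il}$ to the subgraph $u\cup u'\cup c_i\cup c_l$. This gives (1) and (2).

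The group $\pi_1(Y)$ is generated by $u$, $c_1u'c_1^{-1}$, $s=c_1c_2^{-1}$ and $s'=c_1c_3^{-1}$. Every pair of these generators other than $\{s,s'\}$ lies in $\pi_1(F_{12})$ or in $\pi_1(F_{13})$. The element $s^{-1}s'=c_2c_3^{-1}$ lies in $\pi_1(F_{23})$, so $s$ and $s'$ also have a common fixed point, by Facts~\ref{facts}(2). Now (3) follows from Facts~\ref{facts}(3).
\end{proof}

\begin{dfn}
A closed embedded 1-manifold $\gamma$ in $O_j$ or in $\C$ is {\it normal} if it misses the hexagons and the cone points, crosses the boundaries of the vertex disks transversely, and meets each rectangle in arcs of the form $[0,1]\times\{s\}$. We then call $p^{-1}(\gamma)$ a {\it vertical surface}.
\end{dfn}

A vertical surface consists of copies of $F$ and fibered annuli or tori. If $\gamma$ is connected and passes through rectangles $n$ times, then $p^{-1}(\gamma)$ is connected and has genus $n+1$.

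\begin{lem}
\label{lem:free}
Let $D\subset\C$ be a disk with normal boundary. Then $p^{-1}(D)\subset\widehat M$ has free fundamental group.
\end{lem}

\begin{proof}
The components of the intersections of $D$ with the vertex disks, the rectangles and the hexagons are the 0-, 1- and 2-handles of a handle decomposition of $D$. Shrinking the handles to their cores gives a finite, contractible, planar complex $K$. It maps to $\Delta$, sending edges to edges and distinct triangles to distinct triangles.

For a subcomplex $L\subset K$, let $N(L)$ be the preimage in $\widehat M$ of the union of its handles. It consists of a product solid torus for each vertex, a copy of $F\times[0,1]$ for each edge, and a piece $Y$ for each triangle. We show that $\pi_1(N(L))$ is free when $L$ is contractible, by induction on the number of vertices. This is clear if $L$ is a point.

Otherwise $L$ is a tree-like union of edges and triangulated disks that meet at vertices. Choose one of these, say $E$, that meets the others in at most one vertex. If $E$ is an edge, let $v$ be an end of $E$ that lies on no other edge. Suppose that $E$ is a disk. Measure height by a linear function on $\C$ that is not constant on any edge of $\Delta$. Each vertex of $\Delta$ is the top vertex of exactly two triangles, and these share just one edge. So a highest vertex of $E$ lies on $\del E$ and belongs to one or two triangles of $E$. The same holds for a lowest vertex. Let $v$ be one of these two vertices at which $E$ does not meet the rest of $L$.

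Remove $v$ and its open star from $L$. The result $L'$ is contractible, so $\pi_1(N(L'))$ is free. The solid torus over $v$ meets the rest of $N(L)$ in one longitudinal annulus, and so does not affect the fundamental group. There are three cases.

\medskip

\noindent {\bf Case One: $v$ lies on one edge and no triangle.} Up to homotopy, $N(L)$ is obtained from $N(L')$ by attaching $F$ along one boundary circle. That circle is part of a free basis of $\pi_1(F)$, so the group remains free.

\medskip

\noindent {\bf Case Two: $v$ lies on one triangle.} The pieces over the two edges at $v$ are collars on sides of $Y$. So we are attaching $Y$ along its third side. By Lemma~\ref{lem:Y}(1) the group remains free.

\medskip

\noindent {\bf Case Three: $v$ lies on two triangles.} Let $vw$ be their common edge. Apart from collars, we are attaching $Z=Y\cup(F\times[0,1])\cup Y'$, where the middle piece lies over $vw$. Let $F^*$ and $F^{**}$ be the sides of $Y$ and $Y'$ opposite $v$. Then $Z$ is attached along the surface $S$ made of $F^*$, $F^{**}$ and an annulus $A$ on the solid torus over $w$.

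Let $P$ and $P'$ be the pairs of pants of $Y$ and $Y'$ at the corner $w$. In the block over $vw$ they lie on opposite sides and meet the same white annulus. Take a base point in $A$. By Lemma~\ref{lem:Y}(2),
$$\pi_1(Z)=\pi_1(F^*)*_{\pi_1(P)}\pi_1(F)*_{\pi_1(P')}\pi_1(F^{**}).$$
By Lemma~\ref{lem:F} we have $\pi_1(F)=\pi_1(P)*_{\pi_1(A)}\pi_1(P')$. Hence
$$\pi_1(Z)=\pi_1(F^*)*_{\pi_1(A)}\pi_1(F^{**})=\pi_1(S),$$
and attaching $Z$ does not change the fundamental group.
\end{proof}

\begin{pro}
\label{pro:handlebody}
Let $D\subset O_j$ be a disk with normal boundary that contains at most one cone point. Then $p^{-1}(D)\subset M_j$ is a handlebody.
\end{pro}

\begin{proof}
A component of the preimage of $D$ in $\C$ is a disk with normal boundary. The part of $\widehat M$ over it covers $p^{-1}(D)$ with degree one or three. By Lemma~\ref{lem:free} the group of $p^{-1}(D)$ is virtually free, and Lemma~\ref{lem:handlebody} applies.
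\end{proof}

\section{Finding a Fixed Point}
\label{s:fixed}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Fix $k$ as in Section~\ref{s:tower} with $k>k_0$. In view of Property {\bf A}, it remains to show that every action of $\pi_1(M_j)$ on a tree $\tree$ has a fixed point.

By Proposition~\ref{pro:elliptic} the cuffs are elliptic. By Lemma~\ref{lem:rigid} the group of each block has a fixed point, and by Lemma~\ref{lem:Y}(3) so does the group of each piece $Y$. The core of a white solid torus has a power that is a cuff, so it too is elliptic.

We construct an equivariant map $\Phi$ from the universal cover of $M_j$ to $\tree$. Send each lift of each $Y$ to a vertex fixed by its stabilizer, choosing the vertices equivariantly. A lift of a piece $F\times[0,1]$ joins two such lifts, and its stabilizer fixes the segment between their images. Project this lift to $[0,1]$ and map $[0,1]$ linearly onto that segment.

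Now let $\widetilde W$ be a lift of a white solid torus $W$. The space of lifted fibers of $\widetilde W$ is a disk, on which $\pi_1(W)$ acts by rotations. On $\del\widetilde W$ the map $\Phi$ is constant on fibers, so it defines an equivariant map on the boundary of this disk. Send the center of the disk to a vertex fixed by $\pi_1(W)$, and send each radius linearly to a segment. This defines $\Phi$ on $\widetilde W$, and equivariance defines it on the other lifts of $W$.

By construction, the preimage under $\Phi$ of the midpoints of the edges of $\tree$ is the full lift of a vertical surface $p^{-1}(\gamma)$, possibly empty. Each component of $\gamma$ bounds a unique disk in $O_j$ with at most one cone point. Two of these disks cannot cover $O_j$, which has three cone points, so they are nested or disjoint. Let $U\subset O_j$ be the complement of the union of the disks. Then $U$ is connected and misses $\gamma$, and $p^{-1}(U)$ is connected.

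By Proposition~\ref{pro:handlebody} the complement of $p^{-1}(U)$ consists of handlebodies. Hence $\pi_1(p^{-1}(U))\to\pi_1(M_j)$ is onto, and the preimage of $p^{-1}(U)$ in the universal cover is connected. The image of this preimage under $\Phi$ is connected, is invariant, and contains no midpoint. So all its points have the same nearest vertex, and $\pi_1(M_j)$ fixes that vertex.
\end{proof}

\begin{question}
\label{que}
Can a closed hyperbolic 3-manifold have infinitely many non-Haken {\it regular} covers? Is there an infinite tower of {\it double} covers of non-Haken hyperbolic manifolds? For the second question one would like to replace $\Delta$ by the square tiling, but our proof of Lemma~\ref{lem:Y}(3) needs triangles. Since the blocks lift to every $M_j$, the tower also says nothing about the question of Cooper discussed in \cite{calegari-dunfield}: whether large injectivity radius forces a hyperbolic manifold to be Haken.
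\end{question}

\section{Bounding the Heegaard Genus}
\label{s:genus}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
We start with the upper bound. The segment $\sigma$ from $0$ to $\theta^{j+1}$ has length $\sqrt{3d}$. It is the long diagonal of a rhombus that is a fundamental domain for $Q_j$. It projects to a simple loop in $O_j$ that is based at one cone point and separates the other two.

If $j$ is odd then $\sigma$ consists of $\sqrt{3d}$ edges of $\Delta$. If $j$ is even then $\sigma$ consists of altitudes of $2\sqrt d$ triangles, and we push it slightly to one side, off their centers. In both cases the loop crosses the graph dual to the tiling $n\leq2\sqrt d$ times. Push it radially away from the centers of the triangles, so that it misses the hexagons and passes through rectangles $n$ times.

Let $E$ be a small disk about the base point of the loop. The loop cuts the complement of $E$ into disks $D_1$ and $D_2$, each with one cone point and with normal boundary. By Proposition~\ref{pro:handlebody}, $H_i=p^{-1}(D_i)$ is a handlebody, and its genus is $n+1$. The solid torus $p^{-1}(E)$ meets $H_2$ in an annulus whose boundary lies on $\del H_1$. Remove a neighborhood of a spanning arc of this annulus from $H_2\cup p^{-1}(E)$ and add it to $H_1$ as a 1-handle. What remains is a copy of $H_2$ and a solid torus, joined along a disk. We have found a Heegaard splitting of genus $n+2\leq2\sqrt d+2$.

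For the lower bound we use the involution of Property {\bf D}. In the block over an edge $e$, each fixed arc joins a corner at one end of $e$ to the corner at the other end and on the other side of $e$. So in $\widehat M$ the fixed arcs follow the straight lines that pass through midpoints of edges and run midway between adjacent parallel lines of $\Delta$. The fixed circles in $X_j$ correspond to the $Q_j$-orbits of these lines.

The horizontal lines of this kind are $\operatorname{Im}z=\frac{\sqrt3}2(l+\frac12)$ with $l\in\Z$. Two of them lie in the same orbit only if they differ by a translation in $\theta^{j+1}\Lambda\subset3^{\lceil j/2\rceil}\Lambda$. So the number $r$ of fixed circles is at least $3^{\lceil j/2\rceil}\geq\sqrt d$.

By the Smith inequality \cite[Chapter III]{bredon}, the total dimension of the mod 2 homology of the fixed set of an involution is at most that of the manifold. With Poincar\'e duality this gives
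$$2r\leq 2+2\dim H_1(M_j;\Z/2).$$
Finally, $\dim H_1(M_j;\Z/2)\leq g(M_j)$, since each handlebody of a Heegaard splitting carries the first homology.
\end{proof}

\end{document}
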